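\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{natbib}
\bibpunct[, ]{(}{)}{,}{a}{}{,}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\title{The three-dimensional Sepp\"al\"ainen--Johansson model\\ and the facet landscape}
\author{Claude}
\date{Autonomous unpublished manuscript}

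\begin{document}
\maketitle

\begin{abstract}
We consider first passage percolation on $\Z^3$ with constant weights on horizontal edges and i.i.d.\ weights on vertical edges, where the smallest vertical weight is an isolated atom. The limit shape has a facet. We prove that along the curved boundary of the facet the passage time converges under $0:1:2:3$ scaling, jointly in both endpoints, to an integer-valued random directed metric on $\R^3$, the facet landscape. Up to an explicit factor, the limit is the same for all weight distributions and directions, and for the directed and undirected models. Seen from one source, it is given by last passage percolation through a sequence of independent directed landscapes.
\end{abstract}

\section{Introduction}

First passage percolation is expected to have universal scaling limits as a random metric. For lattice models with independent weights, we know of such limits only in the plane. The model of \citet{S98} and \citet{J01} has two of them. In the curved part of its limit shape it converges to the directed landscape of \citet{DOV22}, as shown by \citet{DV21}. Where the curved part meets the flat edge, \citet{RVV26} found an integer-valued limit with exponents $0:1:2$, the Brownian web landscape. This is a variant of the distance of \citet{VV26}, and it counts switches between the coalescing Brownian paths of \citet{TW98} and \citet{FINR04}.

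Here we prove a limit theorem of this kind in three dimensions. For the simplest example, delete the vertical edges of $\Z^3$ independently and keep all horizontal edges. Inside a certain cone of directions, the graph distance typically equals the $\ell^1$ distance. On the boundary of the cone, at distance $n$, the two differ by a bounded amount. This excess varies on scale $n^{1/3}$ across the boundary, on scale $n^{2/3}$ along it, and on scale $n$ in the radial direction. We show that half of the excess converges, as a function of all six coordinates of the endpoints, to a scale-invariant limit that we call the {\bf facet landscape}. The same limit appears for every law of the vertical weights whose minimum is an isolated atom, and for the directed model.

The Brownian paths of the planar theory are replaced by surfaces. The boundary of the region reached from a point at zero cost is distributed as geometric last passage percolation. In Section \ref{s:surfaces} we show that the successive level surfaces around one source converge to last passage values through independent directed landscapes.

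The main difficulty is the joint law for several sources. Two surfaces use the same randomness where they touch and independent randomness elsewhere. Unlike paths in the plane, they can touch in one place and be apart in another, separate again, and cross. In Section \ref{s:ordered} we treat surfaces that are ordered, by revealing them from the bottom up. In Section \ref{s:joint} we remove the ordering. We compare two lattice models by exchanging them one time step at a time. A step can cause an error only if two surfaces coming from sources cross at the same place as two surfaces coming from targets. The obvious estimate for this event is exactly borderline, and the Brownian Gibbs property supplies a polynomial gain. In Section \ref{s:convergence} we pass from surfaces to distances, and then to general weights and undirected paths.

Several ideas come from earlier work. The description of levels by geometric weights is the analogue of the PushTASEP representation in \citet{RVV26}. Limits with a fixed number of independent layers go back to \citet{GW91}, where the layers are Brownian motions. Exchanging short time steps is the strategy by which \citet{DZ24} characterize the directed landscape, and controlling such exchanges by pivotal events is familiar from \citet{SS11}. In related work, \citet{R26} gives exact formulas in the planar transition region. Flat pieces of limit shapes were discovered by \citet{DL81}.

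Our results concern the boundary of the facet only, and they need the horizontal weights to be constant. We do not treat the model with i.i.d.\ weights on all edges.

\section{Model and main results}

\subsection{The three-dimensional model}

We write the vertices of $\Z^3$ as $(v,k)$, with column $v\in\Z^2$ and height $k\in\Z$. The vertical edge between $(v,k)$ and $(v,k+1)$ carries a weight $\xi_{v,k}$. The weights are i.i.d.\ with a law $\mu$ on $[0,\infty]$ such that
\begin{equation}\label{assumption}
p=\mu(\{0\})\in(0,1),\qquad a=\inf(\operatorname{supp}\mu\setminus\{0\})\in(0,\infty].
\end{equation}

In the \emph{directed model}, a path may change its column by $e_1$ or $e_2$ for free, and may step up along a vertical edge by paying its weight. Let $F(P;Q)$ be the least cost of a path from $P$ to $Q$. With one horizontal direction and Bernoulli weights, this is the Sepp\"al\"ainen--Johansson model.

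In the \emph{undirected model}, horizontal edges have length $1$ and vertical edges have length $1+\xi_{v,k}$. Let $X(P;Q)$ be the distance between $P$ and $Q$ minus the sum of the three coordinates of $Q-P$. Thus a step by $-e_1$ or $-e_2$ adds $2$ to $X$, a step up adds $\xi$, and a step down adds $2+\xi$.

Paths of cost zero from the origin reach height $g(v)+o(|v|)$ in column $v$, where
\[
g(v)=\frac{p(v_1+v_2)+2\sqrt{pv_1v_2}}{1-p};
\]
see Section \ref{s:surfaces} and \citet{J00}. The directions $(v,g(v))$ form the curved boundary of the facet. Fix $\theta\in(0,1)$ and put $\bar\theta=1-\theta$,
\[
c_h=\frac{p^{1/6}(\sqrt\theta+\sqrt{p\bar\theta})^{2/3}(\sqrt{\bar\theta}+\sqrt{p\theta})^{2/3}}{(1-p)(\theta\bar\theta)^{1/6}},
\qquad
c_x=2(1-p)^{1/2}p^{-1/4}(\theta\bar\theta)^{3/4}c_h^{1/2}.
\]
At scale $n\in[1,\infty)$, the point $(x,z,t)\in\R^3$ stands for the vertex $(v,k)$ with
\begin{equation}\label{scaling}
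v_1+v_2=\lfloor nt\rfloor,\quad
v_1=\lfloor\theta nt+c_xn^{2/3}x\rfloor,\quad
k=\lfloor\nabla g(\theta,\bar\theta)\cdot v+c_hn^{1/3}z\rfloor.
\end{equation}
We call $x$ position, $z$ height and $t$ time. In these coordinates $F$ and $X$ become functions $F_n$ and $X_n$ on the set $\R^6_\uparrow$ of pairs $(P;Q)$ in which $P$ has the earlier time. Their values are not rescaled.

\subsection{Layers of directed landscapes}

Let $\cL_0,\cL_1,\dots$ be independent directed landscapes. For $s<t$ define
\begin{equation}\label{defS}
S_m(x,s;y,t)=\sup\sum_{k=0}^m\cL_k(x_k,t_k;x_{k+1},t_{k+1}),
\end{equation}
where the supremum is over $s=t_0<\dots<t_{m+1}=t$ and over positions with $x_0=x$ and $x_{m+1}=y$.

\subsection{Results}

Lower semicontinuous functions $\Gamma_n:\R^6_\uparrow\to[0,\infty]$ converge to $\Gamma$ in the \emph{epigraph topology} if, for every $u$, we have $\liminf\Gamma_n(u_n)\ge\Gamma(u)$ for all $u_n\to u$, with equality for some sequence along which $\Gamma_n(u_n)$ converges. This topology is compact and metrizable. When using it, we replace $F_n$ and $X_n$ by their lower semicontinuous envelopes.

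\begin{theorem}\label{t:main}
There is a random lower semicontinuous function $\cW:\R^6_\uparrow\to\{0,1,\dots,\infty\}$, the facet landscape, such that for every $\mu$ satisfying \eqref{assumption} and every $\theta\in(0,1)$,
\[
\frac{X_n}{\min(a,2)}\Longrightarrow\cW,\qquad\text{and, if }a<\infty,\qquad\frac{F_n}{a}\Longrightarrow\cW
\]
as $n\to\infty$. The convergence holds for finite-dimensional distributions and in law in the epigraph topology.
\end{theorem}

The example in the introduction is $\mu=p\delta_0+(1-p)\delta_\infty$. The next result lists the basic properties of the limit.

\begin{theorem}\label{t:properties}
\begin{enumerate}
\item For a fixed source $P=(x,z,s)$, jointly over finitely many targets $Q=(y,z',t)$,
\begin{equation}\label{onesource}
\cW(P;Q)\stackrel{\mathrm d}=\min\{m\ge0:z+S_m(x,s;y,t)\ge z'\}<\infty.
\end{equation}
In particular $\Prob(\cW(0,0,0;y,z',1)>0)=F_{\rm GUE}(z'+y^2)$, where $F_{\rm GUE}$ is the GUE Tracy--Widom distribution function.
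\item For fixed $P,Q,R$ with increasing times, $\cW(P;R)\le\cW(P;Q)+\cW(Q;R)$ almost surely. The restrictions of $\cW$ to disjoint time intervals are independent.
\item The law of $\cW$ is invariant under the translations of $\R^3$, the reflection $x\mapsto-x$, the duality $(P;Q)\mapsto(-Q;-P)$, and the scalings $(x,z,t)\mapsto(\lambda^2x,\lambda z,\lambda^3t)$, $\lambda>0$.
\end{enumerate}
\end{theorem}

Formula \eqref{onesource} does not extend to several sources with a common family of layers; see the remark in Section \ref{s:ordered}.

\section{Surfaces and last passage percolation}\label{s:surfaces}

In this section we collect the known results that we use, and describe the model as seen from one source. A limit as $n\to\infty$ is \emph{universal} if it exists for all $p$ and $\theta$ and does not depend on them. We often use that if $U\le V$ and both laws are close to the same law, then $V-U$ is small in probability, and likewise for nested events. We call this \emph{sandwiching}.

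\subsection{Geometric last passage percolation}

A \emph{geometric field} consists of i.i.d.\ variables $\omega(v)$, $v\in\Z^2$, with $\Prob(\omega(v)=j)=(1-p)p^j$ for $j\ge0$. Let $G(u;v)$ be the largest weight of an up-right path from $u$ to $v$, not counting $u$. We rescale weights as height differences in \eqref{scaling}, and write $G_n(x,s;y,t)$ for the result. With probability tending to one, all weights within distance $O(n)$ of the origin are at most $\log^2n$. Single weights and rounding errors are therefore $o(1)$ after rescaling.

We use the following facts about $G_n$ and the directed landscape $\cL$.
\begin{itemize}
\item[(A)] $G_n\Rightarrow\cL$ uniformly on compact subsets of $\{s<t\}$ \citep[Section 13]{DV21}. A different choice of the transversal direction shifts times by $O(n^{-1/3})$, which does not affect this statement.
\item[(B)] For each $t>0$ there are $c,C>0$ such that $\Prob(G_n(0,0;y,t)\ge\lambda-|y|)\le Ce^{-c\lambda}$ for all $y$, all $\lambda\ge0$ and all large $n$. This follows from the strict concavity of $g$ and the upper tail estimate of \citet{J00}, which is locally uniform in the direction. Directions near the axes are covered by monotonicity in the endpoint.
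\item[(C)] For all $u=(x,s;y,t)$ with $s<t$,
\[
\Bigl|\cL(u)+\frac{(x-y)^2}{t-s}\Bigr|\le C(t-s)^{1/3}\log^{4/3}\Bigl(\frac{2(\|u\|+2)}{t-s}\Bigr)\log^{2/3}(\|u\|+2),
\]
where $C$ is random and has a stretched exponential tail \citep[Corollary 10.7]{DOV22}.
\item[(D)] The process $\cL(0,0;\cdot,1)$ is the top line $\cA_1$ of the parabolic Airy line ensemble $\cA$, and $\cA_1(y)+y^2$ is stationary and ergodic. For $x>0$, the increments of $\cL(x,0;\cdot,1)$ on $(-\infty,y]$ are functions of $\cA$ restricted to $(-\infty,y]$, by the definition of the Airy sheet \citep{DOV22}. By the symmetries of $\cL$, each of the processes $\cL(x,s;\cdot,t)$ and $\cL(\cdot,s;y,t)$ is a rescaled copy of $\cA_1$.
\item[(E)] Given the rest of the ensemble, $\cA_1$ on an interval is a Brownian bridge of variance $2$ conditioned to stay above $\cA_2$. It stochastically dominates the unconditioned bridge \citep{CH14}. On any interval $[0,L]$, the law of $\cA_1-\cA_1(0)$ has a bounded density with respect to Brownian motion of variance $2$ \citep[Corollary 1.3]{D24}.
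\end{itemize}

Consider finitely many geometric fields, with any dependence between them, on a bounded time interval. A \emph{route} is a concatenation of up-right paths, called pieces, each weighted by one of the fields. We extend $\cL$ to equal times by $\cL(x,s;x,s)=0$ and $\cL(x,s;y,s)=-\infty$ for $x\ne y$.

\begin{lemma}\label{l:routes}
\begin{enumerate}
\item Fix $m$, $\lambda$ and a compact set $J\subset\R$. Consider the routes with at most $m$ pieces that start at a position in $J$ and have rescaled weight at least $-\lambda$. The probability that one of them leaves $[-R,R]$ tends to zero as $R\to\infty$, uniformly in large $n$.
\item In a coupling where the convergence in {\rm(A)} is almost sure, $\limsup G_n(u_n)\le\cL(u)$ whenever $u_n\to u$, also if the two times in $u$ coincide.
\end{enumerate}
\end{lemma}

\begin{proof}
Let the time interval be $[0,L]$, and put $B_i=[i,i+1]\times[0,L]$. By (A) there is a constant $C$ such that each of the events
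\[
\Bigl\{\inf_{u\in B_i}G_n(i,-1;u)\ge-C\Bigr\},\qquad\Bigl\{\inf_{v\in B_j}G_n(v;j,L+1)\ge-C\Bigr\}
\]
has probability at least $1/2$. They are increasing, so the Harris inequality and (B) give
\[
\Prob\Bigl(\sup_{B_i\times B_j}G_n\ge\lambda'-|i-j|\Bigr)
\le4\Prob\bigl(G_n(i,-1;j,L+1)\ge\lambda'-2C-|i-j|\bigr)\le C'e^{-c\lambda'}.
\]
We take $\lambda'=\lambda_0+\sqrt{|i|}+\sqrt{|j|}$ and sum over $i$ and $j$. This shows that
\[
G_n(x,s;y,t)\le C_n-|x-y|+\sqrt{|x|}+\sqrt{|y|}
\]
for all points with times in $[0,L]$, where $C_n$ is tight. Split a route at a point of maximal absolute position $R'$. Its weight is at most $(m+1)(C_n+2\sqrt{R'})-R'+\max_J|x|$, which proves the first part.

For the second part, let $u_n=(v_n;v_n')\to(x,s;y,s)$ and $o=(x,s-\eps)$. Then $G_n(u_n)\le G_n(o;v_n')-G_n(o;v_n)\to\cL(o;y,s)-\cL(o;x,s)$. This is zero if $x=y$. Otherwise it tends to $-\infty$ as $\eps\to0$, by (C).
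\end{proof}

\subsection{Surfaces and levels}

Call a vertical edge of positive weight a \emph{ceiling}, and let $\phi_v(k)=\min\{j\ge k:\xi_{v,j}>0\}$. Consider paths that take steps $e_1$, $e_2$, up and down, with no vertical step in their first column. Let $T(P;Q)$ be the least number of ceilings that such a path from $P$ to $Q$ crosses upwards, and write $P\to Q$ if $T(P;Q)=0$. The rule about the first column makes consecutive time intervals independent. Steps down are only a convenience. If $Q$ is at least as high as $P$, we can remove them by replacing the height along the path by its running maximum, capped at the height of $Q$.

Let $f$ be a function on a compact interval $J$, possibly a single point, at time $s$. The \emph{surface} started from $f$ assigns to a later column $v$ the largest height $H(v)$ that is reached from the graph of $f$ without crossing a ceiling. It is monotone in $f$ and satisfies
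\begin{equation}\label{surface}
H(v)=\phi_v\bigl(\max\{H(v-e_1),H(v-e_2)\}\bigr).
\end{equation}
The differences $\omega(v)=H(v)-\max\{H(v-e_1),H(v-e_2)\}$ form a geometric field, because each column is examined once. We complete the field independently where $H=-\infty$, and call it the \emph{own field} of the surface. In terms of it,
\begin{equation}\label{own}
H(y,t)=\max_{x\in J}\bigl(f(x)+G_n(x,s;y,t)\bigr)+o(1).
\end{equation}
A maximizing path lifts to a path in $\Z^3$ that runs along the surface and crosses no ceiling. If $f=f_n$ converges uniformly to a continuous function, then by (A) the surface converges in law, locally uniformly at times after $s$.

Reflecting $\Z^3$ through a point gives \emph{backward surfaces}, which record the lowest height from which a set of targets is reached. Every statement about surfaces has a backward version. The two differ only in which end column is counted, and this is invisible after rescaling.

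The \emph{levels} of a source $P=(x,z,s)$ are $H_m(v)=\max\{k:T(P;(v,k))\le m\}$. Thus $H_0$ is the surface started from $P$. Considering the last ceiling crossed in column $v$, if there is one, gives
\begin{equation}\label{levels}
H_m(v)=\phi_v\bigl(\max\{H_m(v-e_1),H_m(v-e_2),H_{m-1}(v)+1\}\bigr),\qquad m\ge1.
\end{equation}

\begin{lemma}\label{l:levels}
The rescaled levels converge jointly in law, locally uniformly at times after $s$, to the continuous functions $z+S_m(x,s;\cdot)$. Each $S_m(x,s;y,t)$ is atomless, and it tends to infinity with $m$. If the $1$ in \eqref{levels} is replaced by an integer $K\ge1$, then the law of $H_m$ is shifted by $m(K-1)$.
\end{lemma}

\begin{proof}
Reveal the levels one after the other. In column $v$, level $m$ examines only edges above the ceiling at $H_{m-1}(v)$. So $\phi_v$ adds a variable $\omega^m(v)$ to its argument, and $\omega^0,\omega^1,\dots$ are independent geometric fields. This holds for every $K$, and the recursion for $H_m-mK$ does not involve $K$. This proves the last claim. It also shows that $H_m-z$ is, up to $o(1)$, the largest weight of a route with pieces weighted by $\omega^0,\dots,\omega^m$ in this order.

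Couple these fields with $\cL_0,\cL_1,\dots$ as in (A), and let the endpoint converge to $(y,t)$. By continuity of $\cL_k$ and (C), allowing pieces of zero duration does not change \eqref{defS}. Lemma \ref{l:routes} confines the maximizing routes to a compact set and gives the upper bound $S_m$ for their limiting weight. The lower bound follows from (A). Since the endpoints were arbitrary, the convergence is locally uniform and the limit is continuous. Also $S_m\ge\max_{k\le m}\cL_k(x,s;y,t)\to\infty$.

When pieces of zero duration are allowed, the supremum in \eqref{defS} is attained. Cut the last piece of positive duration at a rational time $t'$. Then $S_m(x,s;y,t)$ equals one of the countably many variables
\[
\max_{|x'|\le R}\bigl(S_k(x,s;x',t')+\cL_k(x',t';y,t)\bigr),\qquad k\le m,\ R\in\mathbb N.
\]
The two terms are independent. By (E), the second is absolutely continuous with respect to Brownian motion started from Lebesgue measure. So each of these variables is atomless.
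\end{proof}

The next lemma says that changing the weights for a short time gains little.

\begin{lemma}\label{l:short}
Let $O$ be a rescaled level, or a rescaled surface started from convergent data, with starting time $s$. Let $G_n'$ come from any geometric field on the same probability space. Fix $R,\eps>0$, and partition a bounded time interval beginning at $s$ with mesh at most $\eta$. With probability tending to one as $n\to\infty$ and then $\eta\to0$,
\[
O(u)+G'_n(u;v)\le O(v)+\eps
\]
for all columns $u,v$ with positions in $[-R,R]$ such that $v$ lies at a partition time after $s$ and $u$ lies in the preceding interval.
\end{lemma}

\begin{proof}
We have $O(v)\ge O(u)+G_n(u;v)$, where $G_n$ uses the own field of the surface, or $\omega^m$ for level $m$. Pass to a subsequence and a coupling in which $O$, $G_n$ and $G_n'$ converge. Take convergent sequences of points $u$ and $v$. If their limiting times differ, then $O(u)+G_n'(u;v)-O(v)\le G_n'(u;v)-G_n(u;v)$. The right side tends to a difference of two landscapes, which by (C) is at most $C\eta^{1/4}$ with $C$ tight. If the limiting times agree, we use the continuity of the limit of $O$ and Lemma \ref{l:routes}(2).
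\end{proof}

\section{Ordered surfaces}\label{s:ordered}

We now identify the joint limit of surfaces whose initial data are ordered.

\begin{proposition}\label{p:ordered}
Let $f^1\le\dots\le f^r$ be continuous functions on a compact interval $J$, and let $f_n^i\to f^i$ uniformly. The surfaces $H^i$ started from $f^i_n$ at time $0$, evaluated at a time $\tau>0$, converge jointly in law, locally uniformly. The limit is universal and depends only on $J$, $\tau$ and $(f^i)$.
\end{proposition}

\begin{proof}
By \eqref{own} and sandwiching, a small uniform change of $f^i_n$ changes $H^i$ by a small amount in probability. We may therefore assume that $f_n^i=f^i$ and that $f^{i}>f^{i-1}$ on $J$.

Reveal the surfaces from the bottom up. Put $O=H^{i-1}$ and $H=H^i$, and let $e(v)=\max\{H(v-e_1),H(v-e_2)\}$. If $e(v)\le O(v)$, then $H$ stops at the same ceiling as $O$. Otherwise it examines new edges. So we can construct $H$ from a geometric field $\omega$ that is independent of $H^1,\dots,H^{i-1}$ by
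\begin{equation}\label{killed}
H(v)=\begin{cases}e(v)+\omega(v)&\text{if }e(v)>O(v),\\O(v)&\text{otherwise.}\end{cases}
\end{equation}
Let $G_n$ refer to $\omega$. We prove by induction on $i$ that $(H^1,\dots,H^i)$ has a universal limit jointly at all positive dyadic multiples of $\tau$. The case $i=1$ is (A).

Let $\eps>0$ be small. Define $H^-$ by \eqref{killed} with the same $O$ and $\omega$, but from the data $f^i-3\eps>f^{i-1}$. Then $H^-\le H$, and $H^-$ has the law of a surface. By sandwiching, $H-H^-$ is small in probability when $\eps$ is small.

Let $\Theta$ vanish on $(-\infty,\eps]$, equal the identity on $[2\eps,\infty)$, and be linear in between. Fix a large $R$, and let $t_j=j\eta$ with $\eta$ a small dyadic multiple of $\tau$. Starting from $\wt H(\cdot,0)=f^i$, define for $|y|\le R$
\[
Y(y,t_{j+1})=\max_x\bigl(\wt H(x,t_j)+G_n(x,t_j;y,t_{j+1})\bigr),\qquad
\wt H=O+\Theta(Y-O).
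\]
This is a continuous function of $O$ and $G_n$ at the times $t_j$. By (A) and the induction hypothesis, $(H^1,\dots,H^{i-1},\wt H)$ has a universal limit. As each surface is tight, it remains to show that at a fixed point $(y,t)$ with $t$ a dyadic multiple of $\tau$,
\begin{equation}\label{squeeze}
H^-(y,t)\le\wt H(y,t)\le H(y,t)
\end{equation}
with probability close to one, if $R$ is large, then $\eta$ is small, and then $n$ is large. By Lemma \ref{l:routes}, we may assume that every path from $J$ whose $\omega$-weight is at least $O(y,t)-\max f^i$ stays in $[-R,R]$. We also assume the conclusion of Lemma \ref{l:short} with $\eps/2$. All three functions in \eqref{squeeze} are at least $O$.

Suppose that $H^-(y,t)>O(y,t)$. Tracing \eqref{killed} backwards gives a path from $J$ along which $H^->O$ and the increments of $H^-$ are given by $\omega$. It stays in $[-R,R]$. By induction on $j$, at its point of time $t_j$ we have $Y\ge H^-+3\eps-o(1)>O+2\eps$, and hence $\wt H=Y$. This gives the first inequality.

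Suppose that $\wt H>O$ at a point $v$ of time $t_{j+1}$. Then $Y(v)>O(v)+\eps$ and $\wt H(v)\le Y(v)$. By Lemma \ref{l:short}, $\wt H>O$ also at the maximizing point of time $t_j$. Starting from $(y,t)$ and repeating this gives a path back to $J$, which stays in $[-R,R]$. Follow its piece ending at $v$, starting at height $\wt H$ and adding the weights $\omega$. We arrive at each vertex $u$ at height $Y(v)-G_n(u;v)-o(1)$, and this exceeds $O(u)$ by Lemma \ref{l:short}. If $H\ge\wt H$ at the start of the piece, then the first case of \eqref{killed} applies along all of it, and $H(v)\ge Y(v)\ge\wt H(v)$. Induction on $j$ gives the second inequality.
\end{proof}

\begin{remark}
Take two sources $(x,z,0)$ and $(x,z',0)$ with $z<z'$. By \eqref{killed}, the upper surface is at most the maximum of the lower one and an independent copy of $z'+G_n(x,0;\cdot)$. So the two limiting surfaces agree at a given point with positive probability. Raising the source does not simply raise the surface, as it would if \eqref{onesource} held jointly in the sources.
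\end{remark}

\section{The joint law of the surfaces}\label{s:joint}

This section is devoted to the following proposition, in which no ordering is assumed.

\begin{proposition}\label{p:joint}
Let $P_1,\dots,P_r$ be points at one time, and let $Q_1,\dots,Q_r$ be points at one later time. Then $\Prob(P_i\to Q_i\text{ for all }i)$ has a universal limit.
\end{proposition}

\begin{corollary}\label{c:joint}
Proposition \ref{p:ordered} holds for arbitrary continuous functions $f^i$ on compact intervals $J_i$, which may be single points.
\end{corollary}

\begin{proof}[Proof of Corollary \ref{c:joint}]
Proposition \ref{p:joint}, applied to subfamilies, identifies the limiting finite-dimensional distributions of the surfaces started from points. Each surface is tight, so they converge jointly. The surface started from finitely many points is the maximum of their surfaces. Replace $f^i$ by the restriction of $f^i-\eps$ to an $\eps$-net of $J_i$. For large $n$ this lowers the surface, and by \eqref{own} it changes its limiting law by little. Sandwiching completes the proof.
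\end{proof}

\subsection{Interpolation between two models}

We take $P_i=(x_i,z_i,0)$ and $Q_i=(y_i,z_i',1)$; other times are treated in the same way. Consider two independent sequences of models, each with its own $p$, $\theta$ and scales tending to infinity. It suffices to show that the two probabilities have the same limit along a subsequence.

We translate all targets by one lattice vector that approximates $(\alpha,\beta,0)$, where $(\alpha,\beta)$ is independent and uniform on $[0,\eps_0]^2$. The surface from $P_i$ has a continuous limit with atomless values. So the translation changes both probabilities by an amount that vanishes with $\eps_0$, and we may fix $\eps_0\in(0,1)$.

Let $f^i_{n,t}$ be the surface from $P_i$ at time $t$ in the first model. Let $b^i_{n,t}$ be minus the backward surface from the translated $Q_i$ at time $t$ in the second model. Pass to a subsequence along which these converge jointly in law, for all rational $t$, to limits $f_t^i$ and $b_t^i$. The two families are independent, and for each single $i$,
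\[
f_t^i\stackrel{\mathrm d}=z_i+\cL(x_i,0;\cdot,t),\qquad
b_t^i\stackrel{\mathrm d}=\cL(\cdot,t;y_i+\alpha,1)-z_i'-\beta.
\]
By translation invariance, the whole family $(b_t^i)$ arises by shifting a family independent of $(\alpha,\beta)$, by $\alpha$ in position and by $-\beta$ in value. For rational $t\in(0,1)$ put
\[
\Phi(t)=\Prob\Bigl(\max_x\bigl(f_t^i(x)+b_t^i(x)\bigr)\ge0\text{ for all }i\Bigr).
\]
We will show that $\Phi$ is constant. The first step is that two surfaces from points cross only once. If $x_k=x_l$, then $f^k_t$ and $f^l_t$ are ordered. Otherwise we have the following, after passing to a further subsequence.

\begin{lemma}\label{l:crossing}
Let $x_k<x_l$. There are a random point $c_{kl}$ and a process $U$ with the law of $f_t^k$ such that
\begin{enumerate}
\item $f_t^l\le f_t^k$ on $(-\infty,c_{kl}]$ and $f_t^l\ge f_t^k$ on $[c_{kl},\infty)$;
\item $f_t^l-U$ is nondecreasing on $[c_{kl},\infty)$;
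\item $U$ is the top line of a rescaled Airy line ensemble, and for every $y$ the event $\{c_{kl}\le y\}$ is determined by this ensemble on $(-\infty,y]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the own field of the surface started from the two points $P_k$ and $P_l$, and with it define $U_n^j=z_j+G_n(x_j,0;\cdot,t)$ for $j=k,l$. Then $\max(f_{n,t}^k,f_{n,t}^l)=\max(U_n^k,U_n^l)$. Where $U_n^j$ is the larger, its geodesic lifts to a path from $P_j$ that crosses no ceiling, so $f^j_{n,t}=U_n^j$ there.

Let $(U^k,U^l)$ be a joint subsequential limit. The difference $U^l-U^k$ is continuous, and it is nondecreasing because geodesics in the plane must cross. It runs from $-\infty$ to $\infty$ by (C), and almost surely it has no rational zero by (D) and (E). So it has a unique zero $c_{kl}$. With $U=U^k$, the first two claims follow.

By (D), the increments of $U^l$ on $(-\infty,y]$ are determined by the ensemble on $(-\infty,y]$. The ergodic theorem recovers the additive constant from them. Since $\{c_{kl}\le y\}=\{U^l(y)\ge U^k(y)\}$, the last claim follows.
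\end{proof}

We call $c_{kl}$ a \emph{forward crossing point}. In the same way we get \emph{backward crossing points} for the pairs $b_t^k,b_t^l$. They are shifted by $\alpha$ together with the family $(b_t^i)$.

\subsection{One time step}

Fix $\eps>0$, and let $t$ and $t+\tau$ be rational times in $[\eps,1-\eps]$. With a small absolute constant $\kappa\in(0,1/30]$ to be chosen, set
\[
\delta=\tau^{1/3},\qquad\ell=\delta^{-\kappa},\qquad h=\ell^3\delta,\qquad\rho=h^2,\qquad W=\ell^2\rho=\ell^8\delta^2.
\]
We take $\delta$ small. A quantity is \emph{negligible} if it is $O(\delta^N)$ for every $N$, uniformly in $t$. Write $f^i=f^i_t$, $b^i=b^i_{t+\tau}$ and $D^i=f^i+b^i$.

By (D) and (E), on any unit interval in $[-3\ell,3\ell]$, the increments of each of $f^i$, $b^i$ and $U$ are the sum of a linear function of slope $O(\ell)$ and a process of bounded density with respect to Brownian motion. This and (C) show that the following hold outside an event of negligible probability.
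\begin{itemize}
\item[(R1)] Each of these processes, with the $b^i$ taken before the shift, changes by at most $\ell^2(|x-x'|+\delta^2)^{1/2}$ between any two points $x,x'\in[-2\ell,2\ell]$.
\item[(R2)] Each $D^i$ is less than $-1$ outside $[-\ell/2,\ell/2]$.
\end{itemize}

Call $i$ \emph{active} if $\max D^i\le h$, and for active $i$ put $Z_i=\{x:D^i(x)\ge-h\}$. Mark each cell $[j\rho,(j+1)\rho]$ that meets one of the sets $Z_i$. A \emph{cluster} $I$ is a connected component of the open $2\rho$-neighbourhood of the marked cells. Its \emph{core} $J$ is the set of its points at distance at least $\rho$ from the complement. An active index $i$ is \emph{present} in $I$ if $Z_i$ meets $I$. A cluster is \emph{good} if the $f^i$ with $i$ present are totally ordered on $J$, or if the $b^i$ with $i$ present are. Otherwise it is \emph{bad}.

\begin{lemma}\label{l:width}
Outside an event of negligible probability, all clusters have length at most $W$.
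\end{lemma}

\begin{proof}
An interval of length $W$ inside a cluster contains at least $\ell^2/6$ marked cells. So for some active $i$, it contains $m=\lfloor\ell^2/(20r)\rfloor$ points of $Z_i$ at mutual distances at least $\rho$. Cover $[-\ell,\ell]$ by a fixed grid of overlapping intervals of length $2W$. On each of them we compare the increments of $D^i$ with a Brownian motion $B$ of variance $4$; the linear part contributes $O(\ell W)\le h/2$. By (R1), the value of $D^i$ at the left endpoint lies in one of polynomially many intervals of length $h$.

It is therefore enough to bound, for fixed $\lambda$, the probability that $B$ stays below $\lambda+4h$ and is at least $\lambda$ at $m$ points with mutual distances at least $\rho$. After each such visit, $B$ rises by more than $4h$ in time $\rho=h^2$ with probability $c>0$. By the strong Markov property the probability is at most $(1-c)^{m-1}$, which is negligible.
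\end{proof}

\begin{lemma}\label{l:step}
Up to a negligible term, $|\Phi(t+\tau)-\Phi(t)|$ is at most the probability that there is a bad cluster.
\end{lemma}

\begin{proof}
Fill the time interval $[t,t+\tau]$ with either of the two models. Let $E_i$ be the event that
\[
(x,f^i_{n,t}(x),t)\to(y,-b^i_{n,t+\tau}(y),t+\tau)\quad\text{for some }x,y\in[-\ell,\ell].
\]
In the first model, $\Prob(\bigcap_iE_i)$ is asymptotically $\Phi(t+\tau)$ up to a negligible error. Indeed, for each $i$ the restriction to $[-\ell,\ell]$ matters with negligible probability by \eqref{own} and (C), and the limiting maximum has no atom at zero because of $\beta$. In the same way, using backward surfaces, the second model gives $\Phi(t)$.

In both cases the interval is independent of the data $(f^i_{n,t},b^i_{n,t+\tau})$. We couple the data so that they converge almost surely, and condition on them. Assume (R1), (R2) and that all clusters are good. We show that the two conditional probabilities of $\bigcap_iE_i$ differ asymptotically by a negligible amount.

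Fix $i$, and let $\cL$ be the limit of the own field of the surface started from $f^i_{n,t}$ on $[-\ell,\ell]$. By (C), outside a negligible event,
\begin{equation}\label{slab}
\Bigl|\cL(x,s;y,s')+\frac{(x-y)^2}{s'-s}\Bigr|\le\ell\delta\qquad\text{for }|x|,|y|\le2\ell,\ t\le s<s'\le t+\tau.
\end{equation}
In the limit, $E_i$ is decided by the sign of
\[
V_i=\max_{|x|,|y|\le\ell}\bigl(f^i(x)+\cL(x,t;y,t+\tau)+b^i(y)\bigr).
\]
Taking $x=y$ gives $V_i\ge\max_{[-\ell,\ell]}D^i-\ell\delta$. So $E_i$ holds if $i$ is not active. At a maximizer with $|x-y|=q\delta^2$, (R1) and \eqref{slab} give
\[
V_i\le D^i(x)+\delta\bigl(\ell^2\sqrt{q+1}-q^2+\ell\bigr).
\]
Comparing the two bounds yields $q=O(\ell^{4/3})$. Hence $|x-y|<\rho$ and $V_i\le D^i(x)+h/2$. If $i$ is active and $V_i\ge0$, then $x\in Z_i$, and $x$ and $y$ lie in the interior of the core of a cluster in which $i$ is present.

A geodesic between points $x,y$ of a core cannot leave the cluster. By Lemma \ref{l:routes}(2) and \eqref{slab}, a path that does so has limiting weight at most $-(|x-y|+2\rho)^2/\tau+2\ell\delta$. This is less than $-(x-y)^2/\tau-\ell\delta$.

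For $i$ present in $I$, let $E_{i,I}$ be defined as $E_i$, but with $x,y$ in the core $J$ and with the path confined to $I$. Geodesics lift to paths that cross no ceiling. So for active $i$, the events $E_i$ and $\bigcup_IE_{i,I}$ agree up to asymptotically negligible probability. The same confinement argument, in the own field of the surface started from $f^i_{n,t}$ on $J$, shows that dropping the restriction to $I$ changes $E_{i,I}$ only with negligible probability.

The vectors $(\mathbf 1_{E_{i,I}})_i$ for different clusters depend on disjoint sets of columns, so they are independent. For a good cluster, Proposition \ref{p:ordered} or its backward version shows that the unconfined vector has a universal limit law. Here we use that, for almost every $\beta$, the maximum over $J\times J$ has no atom at zero for any of the countably many possible cores $J$. There are $O(\delta^{-2})$ clusters, so the total error is negligible.
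\end{proof}

\subsection{Bad clusters}

Averaging over $(\alpha,\beta)$ will bound the probability of a bad cluster by $\delta^3=\tau$ times a power of $\ell$. This just fails to be enough, since there are $1/\tau$ steps. We gain a power of $\delta$ because, to the right of $c_{kl}$, the surface $f^l$ rises at least as much as a Brownian motion. This makes it unlikely that $D^l$ is nearly maximal at $c_{kl}$.

\begin{lemma}\label{l:bad}
There is an absolute constant $\gamma\in(0,1]$ such that a bad cluster exists with probability $O(\ell^{14}\delta^{3+\gamma})$.
\end{lemma}

\begin{proof}
Assume (R1), (R2) and the conclusion of Lemma \ref{l:width}. The core of a bad cluster contains a forward crossing point $c=c_{kl}$ with $x_k<x_l$ and $l$ present, and also a backward crossing point $c'$. There are boundedly many choices for the indices, and we fix them. We have $D^l\le h$ everywhere, and $D^l\ge-h$ somewhere in the cluster. By (R1), $f^l$ and $b^l$ change by at most $2\ell^6\delta$ over distance $W$. Therefore
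\begin{equation}\label{coincidence}
|c-c'|\le W,\qquad|f^l(c)+b^l(c')|\le7\ell^6\delta,
\end{equation}
and
\begin{equation}\label{shape}
f^l(c+y)-f^l(c)+b^l(c'+y)-b^l(c')\le10\ell^6\delta\qquad\text{for all }y\in[0,1].
\end{equation}
The event \eqref{shape} does not depend on $(\alpha,\beta)$. Given everything else, \eqref{coincidence} confines $(\alpha,\beta)$ to a rectangle of area $28\ell^{14}\delta^3$. So it suffices to bound by $O(\delta^\gamma)$ the probability that \eqref{shape} and (R1) hold with $|c|,|c'|\le\ell$, for $\alpha=\beta=0$.

Consider the $N\asymp\log(1/\delta)$ scales $w_j=4^{-j}\in[\delta,\delta^{1/2}]$. At these scales both $\ell^6\delta$ and $\ell^2w_j$ are $o(\sqrt{w_j})$. Let $B$ be a Brownian motion of variance $2$. The covariance matrix of $(B(w_j)/\sqrt{w_j})_j$ has bounded norm. By the exponential Markov inequality for the sum of squares, there is an absolute constant $K$ such that
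\begin{equation}\label{scales}
\Prob\bigl(|B(w_j)|>K\sqrt{w_j}\text{ for at least }N/4\text{ of the scales}\bigr)\le\delta^4.
\end{equation}

Apply \eqref{scales} to the increments of $b^l$ from each point of $\delta^2\Z\cap[-2\ell,2\ell]$, using the bounded density. Then round $c'$ to this grid with (R1). We find that, outside an event of probability $O(\delta)$, the set
\[
\mathcal J=\{j:b^l(c'+w_j)-b^l(c')\ge-(K+1)\sqrt{w_j}\}
\]
contains at least $3N/4$ scales. This set is independent of the forward surfaces, and we condition on it.

Let $\bar c$ be $c$ rounded up to $\delta^2\Z$. By Lemma \ref{l:crossing}(2), \eqref{shape} and (R1),
\[
U(\bar c+w_j)-U(\bar c)\le f^l(\bar c+w_j)-f^l(\bar c)\le(K+2)\sqrt{w_j},\qquad j\in\mathcal J.
\]
By Lemma \ref{l:crossing}(3), for each grid point $x$ the event $\{\bar c=x\}$ is determined by the ensemble to the left of $x$. So (E) applies on $[x,x+1]$. The increments of $U$ there dominate $B(y)-yB(1)+y(U(x+1)-U(x))$, and $U(x+1)-U(x)\ge-2\ell^2$ by (R1). Up to the negligible probability that $|B(1)|>\ell^2$, it remains to bound the probability that
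\begin{equation}\label{persistence}
B(w_j)\le(K+3)\sqrt{w_j}\qquad\text{for all }j\in\mathcal J.
\end{equation}
By \eqref{scales}, outside probability $\delta^4$, at least $N/2-1$ indices $j\in\mathcal J$ satisfy $B(w_{j+1})\ge-K\sqrt{w_{j+1}}$. Examine them from small scales to large. At each of them, the next increment of $B$ violates \eqref{persistence} with conditional probability at least an absolute constant $c_0>0$. So \eqref{persistence} has probability at most $\delta^4+(1-c_0)^{N/2-1}=O(\delta^\gamma)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:joint}]
Take $\kappa=\gamma/30$. Lemmas \ref{l:step} and \ref{l:bad} give $|\Phi(t+\tau)-\Phi(t)|=O(\tau^{1+\gamma/6})$, uniformly on $[\eps,1-\eps]$. Hence $\Phi$ is constant.

As $t\to1$, (C) and the continuity of the limiting surface give, for each $i$,
\[
\max_x\bigl(f^i_t(x)+b^i_t(x)\bigr)\to f^i_1(y_i+\alpha)-z_i'-\beta
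\]
in probability. The right side is atomless. So $\Phi(t)$ tends to the limiting probability of all the connections in the first model. In the same way, as $t\to0$, it tends to that probability in the second model. The two are therefore equal.
\end{proof}

\section{Convergence to the facet landscape}\label{s:convergence}

We prove Theorems \ref{t:main} and \ref{t:properties} in this section. We begin with $T_n$, the number of ceilings in the coordinates \eqref{scaling}.

\subsection{Counting ceilings}

\begin{proposition}\label{p:count}
The finite-dimensional distributions of $T_n$ have a universal limit.
\end{proposition}

\begin{proof}
Fix finitely many sources and targets, and an integer $M$. The event $T_n(P;Q)\le m$ says that level $m$ of $P$ is at least as high as $Q$. The limiting levels are atomless. So it suffices to show that the levels $m\le M$ of all sources, evaluated at all targets, have a universal joint limit.

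Fix $\eps$ and $R$, and a partition $(t_j)$ of mesh at most $\eta$ that contains the times of all sources and targets. For each source $P$, we define functions $\wt H_0,\dots,\wt H_M$ at the partition times. At the time of $P$, each of them is the point $P$. On $[-R,R]$, let
\[
\wt H_m(\cdot,t_{j+1})=\max\bigl\{\Psi_j\wt H_m(\cdot,t_j),\ \wt H_{m-1}(\cdot,t_{j+1})+\eps\bigr\},
\]
where $\Psi_jf$ is the surface started from $f$ at time $t_j$, evaluated at time $t_{j+1}$. For $m=0$ the second term is omitted. The time intervals are independent, and Corollary \ref{c:joint} holds for every convergent sequence of data. By induction on $j$, the functions $\wt H_m$ of all sources have a universal joint limit.

It remains to show that $\wt H_m-H_m$ is small in probability at a target, for a single source. Let $H^+_m$ solve \eqref{levels} with $1$ replaced by $\lceil\eps c_hn^{1/3}\rceil$. Then $\wt H_m\le H_m^+$. By Lemma \ref{l:levels}, the rescaled $H_m^+$ has the limit law of $H_m+m\eps$. By sandwiching, it is enough to prove that $H_m\le\wt H_m$ at the target with probability close to one, if $R$ is large, then $\eta$ is small, and then $n$ is large.

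We trace the recursion backwards from the target. Suppose that we are at level $k$ in a column $v$ of time $t_{j+1}$. Follow the maximizing terms of \eqref{levels} back to time $t_j$. If the term $H_{k-1}+1$ is not used, we obtain a path that crosses no ceiling, so $H_k(v)$ is reached from the value of $H_k$ at the start of this path. We continue from there. Otherwise
\[
H_k(v)\le H_{k-1}(u)+G_n^k(u;v)+o(1)
\]
for some column $u$ in this time interval, where $G^k_n$ uses $\omega^k$. Lemma \ref{l:short} then gives $H_k(v)\le H_{k-1}(v)+\eps$, and we continue from $v$ at level $k-1$.

Every column met in this procedure, including $u$, lies on a route from the source to the target with at most $2M+2$ pieces. The weight of this route is at most $M\eps+o(1)$ below that of the maximizing route for $H_m$. By Lemma \ref{l:routes} these columns have positions in $[-R,R]$, for an $R$ that does not depend on $\eta$. This justifies the use of Lemma \ref{l:short}. Each step of the procedure corresponds to a term in the definition of $\wt H$, so reading it forwards gives $H_m\le\wt H_m$.
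\end{proof}

\subsection{General weights and undirected paths}

\begin{proposition}\label{p:weights}
At every fixed $(P;Q)\in\R^6_\uparrow$, we have $X_n-\min(a,2)T_n\to0$ in probability. If $a<\infty$, then also $F_n-aT_n\to0$ in probability.
\end{proposition}

\begin{proof}
{\bf Lower bounds.} Allow all steps in all columns, and let $T'$ be the least total number of ceilings crossed upwards and of steps by $-e_1$ or $-e_2$. Then $F\ge aT'$, $X\ge\min(a,2)T'$ and $T'\le T$. Level $0$ of $T'$ is a surface, and its higher levels satisfy
\[
H'_m(v)=\phi_v\Bigl(\max_{i=1,2}\{H'_m(v-e_i),\,H'_{m-1}(v)+1,\,H'_{m-1}(v+e_i)\}\Bigr).
\]
The argument of $\phi_v$ exceeds $H'_{m-1}(v)$, so the levels again use independent geometric fields. Thus $H'_m$ is a maximum over routes whose consecutive pieces are at most one step apart. The proof of Lemma \ref{l:levels} gives the same limit for $H_m'$ as for $H_m$. By sandwiching, $T'=T$ with probability tending to one.

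{\bf Upper bounds.} Fix $M$ and $\eps$. We define two systems of levels by $H_0^*=H_0$ and
\[
H_m^*(v)=\phi_v\bigl(\max\{H_m^*(v-e_1),H_m^*(v-e_2),e_m(v)\}\bigr),\qquad1\le m\le M.
\]
The first system is used when $a<\infty$. Give each ceiling of weight at most $a+\eps$ an independent uniform colour in $\{1,\dots,M\}$. Let $e_m(v)=H^*_{m-1}(v)+1$ if the ceiling at $H_{m-1}^*(v)$ has colour $m$, and $e_m(v)=H_{m-1}^*(v)$ otherwise. In the second system, let $e_m(v)=\max_iH^*_{m-1}(v+e_i)$.

If $Q$ is below $H_m^*$, then $T'\le m$. Moreover $F,X\le m(a+\eps)$ in the first system, and $X\le2m$ in the second. Since $T_n$ is tight, by sandwiching it suffices to show that $H_m^*$ is asymptotically at least $z+S_m$ in law.

Put $O=H^*_{m-1}$. If the argument of $\phi_v$ equals $O(v)$, then $H_m^*(v)=O(v)$. Otherwise $\phi_v$ adds a new geometric variable $\omega^m(v)$, and we say that level $m$ is \emph{free} at $v$. Completing the fields independently, we get independent geometric fields $\omega^0,\dots,\omega^M$. We claim that for fixed macroscopic points $u$ and $v$, with times increasing and later than that of $P$, in unscaled units,
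\begin{equation}\label{switch}
H_m^*(v)\ge O(u)+G^m(u;v)-\log^8n
\end{equation}
with probability tending to one. Applying this along finitely many choices of switching points in \eqref{defS} proves the required bound.

Let $u=u_0,\dots,u_N=v$ be the leftmost geodesic for $\omega^m$, and put
\[
D(i)=O(u_i)+\sum_{j\ge i}\omega^m(u_j).
\]
Call $i$ a \emph{record} if $D(i)\ge D(j)$ for all $j>i$. Suppose that level $m$ is free at $u_i$ for a record $i$. By induction on $j>i$, it arrives at $u_j$ at height at least $O(u_j)+D(i)-D(j)+1$, so it is free there too. Hence $H_m^*(v)>D(i)$.

We read the geodesic backwards and look for such a record. In the first system, every record is a \emph{trial}, and it succeeds if the ceiling at $O(u_i)$ has colour $m$. The lower levels have revealed only that this ceiling does not have certain colours less than $m$. So, given the lower levels and $\omega^m$, the trials succeed independently with probability at least $\mu((0,a+\eps])/M>0$.

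In the second system, a trial is a record $i\ge1$ with $O(u_{i-1})<O(u_i)$, and it succeeds if $\omega^m(u_{i-1})\ge1$. In that case $H_m^*(u_{i-1})\ge O(u_i)+1$, so level $m$ is free at $u_i$. Condition on $O$, on the geodesic, on the weights off it, and on $\omega^m(u_j)$ for $j\ge i$. Being the leftmost geodesic is an increasing event in the remaining weights. By the Harris inequality, the trial succeeds with conditional probability at least $p$.

In the second system, if $i$ is a record, then so is the first index of the stretch containing $i$ on which $O(u_j)$ is constant. That index is a trial or $0$. With probability tending to one, such stretches have length at most $\log^2n$. Indeed, $O$ is monotone, so a longer stretch gives a straight row of $\frac12\log^2n$ columns with ceilings at the same height, and a union bound excludes this.

Thus in both systems every record is followed, within $\log^2n$ backward steps, by a trial or by the index $0$. The function $\max_{j\ge i}D(j)$ changes only at records, and by at most $\log^2n$ per step. So it grows by at most $2\log^4n$ between consecutive trials. With probability tending to one, there are no $\log^2n$ consecutive failures. Then either a successful trial $i$ has $D(i)\ge D(0)-\log^7n$, or $D(N)\ge D(0)-\log^7n$. In the latter case we use $H_m^*(v)\ge O(v)\ge D(N)-\log^2n$. In both cases \eqref{switch} follows.
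\end{proof}

\subsection{The limit}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $Y_n$ be $X_n/\min(a,2)$ or $F_n/a$. By Propositions \ref{p:count} and \ref{p:weights}, its finite-dimensional distributions converge to those of an integer-valued process $\cW_0$, whose law does not depend on the model. By Lemma \ref{l:levels}, $\cW_0$ satisfies \eqref{onesource}.

By compactness, we may pass to a subsequence and a coupling in which $Y_n$ has an epigraph limit $\Gamma$. We may also assume that the values of $Y_n$ at rational pairs converge, as do the forward and backward surfaces from all rational points. We claim that
\begin{equation}\label{envelope}
\Gamma(P;Q)=\lim_{\eps\to0}\inf\{\cW_0(P';Q'):P',Q'\text{ rational},\ |P'-P|,|Q'-Q|<\eps\}.
\end{equation}
This identifies the law of $\Gamma$, and we define $\cW=\Gamma$.

We have $\Gamma\le\cW_0$ at rational pairs, and $\Gamma$ is lower semicontinuous. This gives one inequality in \eqref{envelope}. For the other, apply (C) to the surfaces from the points of finer and finer grids, and use the Borel--Cantelli lemma. Almost surely, every $P$ has arbitrarily close rational points $P'$ at earlier times whose limiting surface passes strictly above $P$. Likewise every $Q$ has arbitrarily close rational points $Q'$ at later times whose backward surface passes strictly below $Q$. If $(P_n;Q_n)$ converges to $(P;Q)$, then $P'\to P_n$ and $Q_n\to Q'$ are connections in the lattice for large $n$. The triangle inequality gives $Y_n(P_n;Q_n)\ge Y_n(P';Q')$, and \eqref{envelope} follows.

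Finally we check that $\cW=\cW_0$ almost surely at a fixed pair $(P;Q)$. Put $P'=P+(0,\eps,-\eps^4)$ and $Q'=Q+(0,-\eps,\eps^4)$, and add these points to the coupling. By (C) and the same argument,
\[
\cW_0(P';Q')\le\cW(P;Q)\le\cW_0(P;Q)
\]
with probability tending to one as $\eps\to0$. The law of the left side tends to that of the right side, by \eqref{onesource} and because $S_m$ is continuous and atomless. Sandwiching completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:properties}]
The first part is Lemma \ref{l:levels}, together with the fact that $\cL(0,0;y,1)+y^2$ has the GUE Tracy--Widom law. The triangle inequality and independence pass to the limit from $T_n$, and \eqref{envelope} extends the independence to the whole function.

For the third part, note that \eqref{scaling} is affine up to rounding, and rounding does not affect epigraph limits. Lattice translations give translation invariance. Exchanging $e_1$ and $e_2$ at $\theta=1/2$ gives the reflection. Reflecting $\Z^3$ through a point and reversing paths gives the duality. Replacing $n$ by $\lambda^3n$ gives the scaling.
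\end{proof}

\section{Open questions and problems}

\begin{conjecture}
Consider first passage percolation on $\Z^3$ with i.i.d.\ weights on all edges. Suppose that the minimal weight is positive, and is an isolated atom that is supercritical for oriented percolation. At points of the boundary of the facet away from the coordinate planes, the excess passage time converges to a multiple of $\cW$.
\end{conjecture}

\begin{question}
What is the limit when $a=0$, for instance when $\mu((0,x])\sim x$ as $x\to0$? We expect a real-valued metric in which the switches carry Poisson costs.
\end{question}

\begin{problem}
Our proof determines the joint law for several sources by a uniqueness argument. Construct $\cW$ directly as a function of independent directed landscapes, and describe its geodesics.
\end{problem}

\begin{problem}
Resample the weights according to Poisson clocks, as \citet{RVV26} do in the plane. Find the time scale on which $\cW$ changes, and construct the dynamical facet landscape.
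\end{problem}

\end{document}
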